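# Harnack Inequalities and Gradient Estimates for Non-Uniformly Elliptic Equations in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract** This paper is concerned with elliptic equations in nondivergence form in two variables whose ellipticity ratio is unbounded. It is shown that integrability of the ratio implies the Harnack inequality and an interior Lipschitz estimate, with optimal dependence of the constants, and that no weaker integrability implies either of them. This settles the planar case of a conjecture of Bowman and covers the endpoint as well. For quasilinear equations whose ellipticity ratio is at most $g(|\nabla u|)$, it is shown that an interior gradient estimate holds, with no further structure assumed, if and only if $\int^\infty s\,ds/g(s)=\infty$.

## 1 Introduction

This paper deals with interior estimates for equations $\sum a_{ij}\partial_{ij}u=0$ whose coefficients are neither continuous nor uniformly elliptic. The degeneracy is measured by the *ellipticity ratio* $\mu$, the quotient of the largest and the smallest eigenvalue of $(a_{ij})$.

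For bounded $\mu$ the theory is classical. The Harnack inequality was proved by Serrin [18] in the plane and by Krylov and Safonov [13] in all dimensions. In the plane the gradient can be estimated too (see Nirenberg [16]). For unbounded $\mu$, optimal integrability conditions are known in divergence form (see Bella and Schäffner [3]). In nondivergence form, large-scale estimates under moment conditions have been obtained in the study of random media (see [2,11]).

Recently Bowman [4] studied the assumption $\mu\in L^p$ in dimension $d$. He proved a weak Harnack inequality and a local maximum principle for $p>d-1$, and the Harnack inequality for $p$ sufficiently large. He conjectured that $p>d-1$ is the right range for the latter, and showed that it fails for $p<d-1$ when $d\ge3$. He also noted that his results give no Hölder modulus of continuity at small scales.

We answer these questions for $d=2$. Precisely, writing $z=(x,y)$ for points of $\mathbb R^2$, we consider the linear equation

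$$\sum_{i,j=1}^2a_{ij}(z)\,\partial_{ij}u=0 \tag{1.1}$$

with measurable coefficients. We also consider the quasilinear equation

$$\sum_{i,j=1}^2a_{ij}(z,u,\nabla u)\,\partial_{ij}u=0, \tag{1.2}$$

about which we assume only that its ellipticity ratio is at most $g(|\nabla u|)$.

Our results may be summarized as follows.

(1) If $\mu\in L^1$, nonnegative solutions of (1.1) satisfy the Harnack inequality with constant $\exp(C\|\mu\|_{L^1})$ (Theorem 3.1). A Liouville theorem follows, in which the averages of $\mu$ may be unbounded (Theorem 3.3).

(2) If $\mu\in L^1$, solutions of (1.1) satisfy interior Lipschitz and $W^{2,1}$ estimates with constant $C\|\mu\|_{L^1}$ (Theorem 3.2).

(3) The Harnack and Lipschitz constants have optimal growth. Both estimates fail if $L^1$ is replaced by $L^p$ with $p<1$, or by any other sublinear integrability condition (Theorem 3.4).

(4) All equations (1.2) with a given $g$ admit an interior gradient estimate if and only if $\int^\infty s\,ds/g(s)=\infty$ (Theorems 4.1 and 4.2).

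Thus in the plane the Harnack inequality holds exactly for $p\ge1$. Our arguments are two-dimensional, and we make no claim about the conjecture for $d\ge3$.

Regarding (4), interior gradient estimates in the plane are known for equations of minimal surface or mean curvature type (Finn [6], Jenkins and Serrin [12], Simon [20]; see also Meyers [14] for another class). For equations of that type the ratio grows quadratically and the direction of degeneracy is tied to $\nabla u$. We impose no such restriction. The integral condition in (4) is of Bernstein–Nagumo type. Conditions of this kind occur in boundary gradient estimates [19] and in parabolic equations with one space variable [1].

Several ideas in the proofs come from earlier work. Sliding paraboloids were used by Cabré [5] and Savin [17], and Proposition 3.1 adapts Mooney's argument [15] comparing contact sets of consecutive openings. The use of planar topology in the Harnack inequality goes back to [18]. Counting the nodal arcs at a point of tangency is a classical device for minimal surfaces (see, e.g., [7]), which we combine here with a partial Legendre transform.

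Section 2 collects notation and general properties of solutions. Linear equations are treated in Sect. 3 and quasilinear equations in Sect. 4.

## 2 General Theory

This section contains the facts common to both classes of equations.

### 2.1 Notions, Assumptions, and Definitions

Let $\Omega\subset\mathbb R^2$ be open. We write $B_r(z)$ for the open disc, $B_r=B_r(0)$, and $\frac12B$ for the disc concentric with $B$ of half the radius. Further, $|E|$ is the outer Lebesgue measure of $E$, and $\|\cdot\|$ is the operator norm. The letter $C$ stands for absolute constants unless stated otherwise.

**(E)** (Ellipticity) *The matrix $A=(a_{ij})$ is measurable on $\Omega$, and is symmetric and positive definite almost everywhere.*

Its ellipticity ratio is denoted by $\mu(z)\in[1,\infty)$. For a disc $B\subset\Omega$ we put

$$\bar\mu(B):=\frac1{|B|}\int_B\mu .$$

**Definition 2.1** (*Solution*) A *solution* of (1.1) in $\Omega$ is a function $u\in W^{2,2}_{\rm loc}(\Omega)$ satisfying (1.1) almost everywhere.

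We need the following theorem of Gol'dshtein and Vodop'yanov [8] on mappings of finite distortion (see also [9, Chapter 2]).

**Proposition 2.1** *Let $f\in W^{1,2}_{\rm loc}(\Omega,\mathbb R^2)$ satisfy $\|Df\|^2\le K\det Df$ a.e., where $K\ge1$ is finite a.e. Then $f$ has a continuous representative. On every closed disc in $\Omega$, each component of $f$ attains its maximum and its minimum on the boundary circle.*

Consider two paths in a closed rectangle with endpoints on its boundary. We say that their endpoints *alternate* if they are four distinct points and those of one path separate, on the boundary, those of the other. The following standard facts express the homotopy invariance of the intersection number modulo 2.

- **(T1)** Paths whose endpoints alternate have a common point.
- **(T2)** If two polygonal paths meet exactly once, at an interior point where they cross transversally, then their endpoints alternate.

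### 2.2 General Properties of Solutions

**Proposition 2.2** *Assume* (E), *and let $u$ be a solution of* (1.1) *in $\Omega$.*

(i) (Saddle property) *Wherever* (1.1) *holds with $A$ positive definite, the eigenvalues of $D^2u$ either both vanish or have opposite signs, and the modulus of each is at most $\mu$ times that of the other. In particular,*

$$\det D^2u\le0,\qquad |\Delta u|^2\le\|D^2u\|^2\le\mu\,|\det D^2u|. \tag{2.1}$$

(ii) (Oscillation of the gradient) *$u\in C^1(\Omega)$, and for $r<s$ with $\overline{B_s(z)}\subset\Omega$,*

$$\operatorname*{osc}_{B_r(z)}\partial_iu\le\frac1{s-r}\int_{B_s(z)}\|D^2u\|,\qquad i=1,2. \tag{2.2}$$

(iii) (Area inequality) *$\nabla u$ is differentiable a.e. For $t\ge0$, the map $\Psi(z)=tz+\nabla u(z)$ satisfies $|\Psi(Z)|\le\int_Z|\det D\Psi|$ for all Borel sets $Z\subset\Omega$.*

(iv) (Maximum principle) *If $V\Subset\Omega$ is open, then the maximum and the minimum of $u$ over $\overline V$ are attained on $\partial V$.*

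*Proof* (i) In an orthonormal eigenbasis of $D^2u$, with eigenvalues $\kappa_1,\kappa_2$, the equation reads $\alpha_1\kappa_1+\alpha_2\kappa_2=0$. Both $\alpha_i$ lie between the eigenvalues of $A$, which gives the assertion.

(ii) By (2.1), Proposition 2.1 applies to $f=(u_x,-u_y)$. Hence $u\in C^1$, and for a.e. $\rho\in(r,s)$,

$$\operatorname*{osc}_{B_r(z)}\partial_iu\le\operatorname*{osc}_{\partial B_\rho(z)}\partial_iu\le\int_{\partial B_\rho(z)}\|D^2u\|.$$

Integration in $\rho$ gives (2.2).

(iii) By (2.2), $\nabla u$ has a finite pointwise Lipschitz constant at every Lebesgue point of $\|D^2u\|$. By Stepanov's theorem it is differentiable a.e. The inequality then follows from the area formula once we know that $\Psi$ maps null sets to null sets.

Let $Z$ be null and put $d\nu=(1+\|D^2u\|^2)\,dz$. Given $\varepsilon>0$, take an open set $O$ with $Z\subset O\subset\Omega$ and $\nu(O)<\varepsilon$. Every $z\in Z$ admits arbitrarily small $r$ with $\nu(B_{10r}(z))\le10^3\nu(B_r(z))$. Indeed, otherwise $\nu(B_r(z))=O(r^3)$, whereas $\nu(B_r(z))\ge\pi r^2$.

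By Vitali's lemma there are disjoint discs $B^k$ of this kind such that $10B^k\Subset O$ and the discs $5B^k$ cover $Z$. By (2.2) and the Cauchy–Schwarz inequality, $|\Psi(5B^k)|\le C(t)\nu(10B^k)$. Summation gives $|\Psi(Z)|\le10^3C(t)\varepsilon$.

(iv) Suppose that $\max_{\overline V}u>\max_{\partial V}u$. For all $\xi$ in a small closed disc about $0$, the function $u(z)-\xi\cdot z$ attains its maximum over $\overline V$ only in $V$. Let $Z$ be the compact set of all these maximum points. Almost everywhere on $Z$ we have $D^2u\le0$, and hence $D^2u=0$ by (i). So $|\nabla u(Z)|=0$ by (iii), although $\nabla u(Z)$ contains a disc. This is a contradiction. The same argument applies to $-u$. □

## 3 Linear Equations with Integrable Ellipticity Ratio

In this section we study (1.1) under (E) and the following assumption on a disc $B=B_R(z_0)\subset\Omega$.

**(LA)** (Integrability) *$\mu\in L^1(B)$.*

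### 3.1 Harnack Inequality, Lipschitz Estimate, and Liouville Property

The main results of this subsection read as follows.

**Theorem 3.1** (Harnack inequality) *Assume* (E) *and* (LA). *Every nonnegative solution of* (1.1) *in $B$ satisfies*

$$\sup_{\frac12B}u\le\exp\big(C\bar\mu(B)\big)\inf_{\frac12B}u .$$

**Theorem 3.2** (Lipschitz and $W^{2,1}$ estimates) *Assume* (E) *and* (LA). *Every bounded solution of* (1.1) *in $B$ satisfies*

$$R\sup_{\frac12B}|\nabla u|+\int_{\frac12B}\|D^2u\|\le C\,\bar\mu(B)\operatorname*{osc}_Bu .$$

**Theorem 3.3** (Liouville property) *There is an absolute constant $c_0>0$ with the following property. Assume* (E) *with $\Omega=\mathbb R^2$, and*

$$\liminf_{R\to\infty}\frac{\bar\mu(B_R)}{\ln R}<c_0 .$$

*Then every solution of* (1.1) *in $\mathbb R^2$ which is bounded below is constant.*

We begin with a measure estimate. For the proof of Theorem 3.1 it is essential that it concerns a single connected component of a sublevel set.

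**Proposition 3.1** (Size of a component) *Assume* (E). *Let $u\ge0$ be a solution in a neighborhood of $\overline{B_{3r}(z_*)}$, let $\tau>0$ satisfy $u(z_*)\le\tau$, and let $n\ge1$ be an integer. Let $U$ be the component of $\{u<2^{n+1}\tau\}\cap B_{3r}(z_*)$ containing $z_*$. Then*

$$|B_r(z_*)\setminus U|\le\frac4n\int_{B_{3r}(z_*)}\mu .$$

*Proof* By scaling we may take $z_*=0$ and $r=\tau=1$. For $1\le a\le2^n$ and $\xi\in\overline{B_1}$ put

$$w_a(\xi):=\min_{z\in\overline U}\Big(u(z)+\frac a2|z-\xi|^2\Big),\qquad P_{a,\xi}(z):=w_a(\xi)-\frac a2|z-\xi|^2 .$$

Thus $P_{a,\xi}\le u$ on $\overline U$, with equality exactly at the minimizers. Let $K_a$ be the compact set of all minimizers, as $\xi$ runs over $\overline{B_1}$.

Comparison with $z=0$ gives $w_a(\xi)\le1+a/2$. So a minimizer $z$ satisfies $u(z)\le2^n$ and $|z|\le1+\sqrt3<3$. Since $\partial U\subset\partial B_3\cup\{u=2^{n+1}\}$, it follows that $K_a\subset U$, and that

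$$\xi=z+a^{-1}\nabla u(z). \tag{3.1}$$

Consequently, a point $z\in U$ belongs to $K_a$ if and only if $z+a^{-1}\nabla u(z)\in\overline{B_1}$ and

$$u(z')\ge u(z)+\nabla u(z)\cdot(z'-z)-\frac a2|z'-z|^2\qquad\forall z'\in\overline U .$$

For fixed $z$, each of these two conditions defines an interval of values of $a$. Therefore the sets

$$Z_a:=K_{2a}\setminus K_a,\qquad a=1,2,4,\dots,2^{n-1},$$

are pairwise disjoint. With $F:=\overline{B_1}\setminus U$, it remains to prove that for each such $a$,

$$|F|\le4\int_{Z_a}\mu . \tag{3.2}$$

Call $(z_0,\xi_0)\in F\times\overline{B_1}$ *optimal* if $\xi_0$ maximizes $\xi\mapsto P_{a,\xi}(z_0)$ over $\overline{B_1}$. Every $z_0\in F$ belongs to an optimal pair. Let $Y\subset\overline{B_1}$ be the set of midpoints $(z_0+\xi_0)/2$ of optimal pairs.

Adding the inequalities which express the optimality of two pairs gives $(z_0-z_0')\cdot(\xi_0-\xi_0')\ge0$. So their midpoints are at distance at least $|z_0-z_0'|/2$. Hence $F$ is the image of $Y$ under a 2-Lipschitz map, and

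$$|F|\le4|Y|. \tag{3.3}$$

Let $\xi_1=(z_0+\xi_0)/2\in Y$, and let $z_1\in K_{2a}$ be a minimizer in the definition of $w_{2a}(\xi_1)$. We claim that $z_1\notin K_a$. Otherwise $P_{a,\xi'}(z_1)=u(z_1)$ for some $\xi'\in\overline{B_1}$. By (3.1),

$$a(\xi'-z_1)=\nabla u(z_1)=2a(\xi_1-z_1),$$

that is, $\xi'-\xi_0=z_0-z_1$. The affine function $\ell=P_{a,\xi'}-P_{a,\xi_0}$ therefore has gradient $a(z_0-z_1)$. We have $\ell(z_1)\ge0$ because $P_{a,\xi_0}\le u$ on $\overline U$, and $\ell(z_0)\le0$ by optimality. Thus

$$a|z_0-z_1|^2=\ell(z_0)-\ell(z_1)\le0 .$$

This is impossible, since $z_1\in U$ and $z_0\notin U$. The claim follows.

So $Y$ is contained in the image of $Z_a$ under $z\mapsto z+(2a)^{-1}\nabla u(z)$. Almost everywhere on $K_{2a}$ we have $D^2u\ge-2aI$. By Proposition 2.2(i), the eigenvalues of $(2a)^{-1}D^2u$ at such a point are $-t$ and $t'$, with $0\le t\le1$ and $0\le t'\le\mu t$. Hence

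$$0\le\det\big(I+(2a)^{-1}D^2u\big)\le(1-t)(1+\mu t)\le\mu(1-t^2)\le\mu .$$

By Proposition 2.2(iii), $|Y|\le\int_{Z_a}\mu$. Together with (3.3) this gives (3.2). □

*Proof of Theorem 3.1* Let $B=B_1$ and $M=\int_{B_1}\mu\ge\pi$. Fix $\tau>\inf_{B_{1/2}}u$. By Proposition 2.2(iv) there is $z_0$ with $|z_0|=3/4$ and $u(z_0)\le\tau$.

Put $\rho=1/50$ and $L=300$. Let $\zeta_0=z_0,\zeta_1,\dots,\zeta_L=z_0$ be equally spaced points going once around the circle $|z|=3/4$. Consecutive points are joined by arcs of length less than $\rho$. Let $n$ be the least integer with $4M/n<\pi\rho^2/2$, and put $T=2^{n+1}$. Then $T\le e^{CM}$.

Suppose that $j<L$ and that $z_j\in B_\rho(\zeta_j)$ has been chosen with $u(z_j)\le T^j\tau$. Let $U_j$ be the component of $\{u<T^{j+1}\tau\}\cap B_{9\rho}(z_j)$ containing $z_j$. By Proposition 3.1,

$$|B_{3\rho}(z_j)\setminus U_j|<\tfrac12\pi\rho^2 .$$

The discs $B_\rho(\zeta_j)$ and $B_\rho(\zeta_{j+1})$ lie in $B_{3\rho}(z_j)$, so $U_j$ covers more than half of each. We may therefore choose $z_{j+1}\in U_j\cap B_\rho(\zeta_{j+1})$, and at the last step we may choose $z_L\in U_{L-1}\cap U_0$.

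Join $z_j$ to $z_{j+1}$ within $U_j$ for $0\le j<L$, and join $z_L$ to $z_0$ within $U_0$. This gives a closed path $\gamma$ on which $u\le T^L\tau$.

Since $U_j\subset B_{10\rho}(\zeta_j)$ and $11\rho<1/4$, the path $\gamma$ is homotopic to the circle $|z|=3/4$ within the annulus $1/2<|z|<1$. Hence $B_{1/2}$ lies in a bounded component of $\mathbb R^2\setminus\gamma$, and this component is compactly contained in $B_1$. By Proposition 2.2(iv), $u\le T^L\tau$ on $B_{1/2}$. It remains to let $\tau$ decrease to $\inf_{B_{1/2}}u$. □

*Proof of Theorem 3.2* Let $B=B_1$, $M=\int_{B_1}\mu\ge\pi$ and $H=\operatorname{osc}_{B_1}u$. After subtracting a constant, $|u|\le H$. Fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{3/4}$, and put

$$E:=\int\eta^2|\nabla u|^2,\qquad I:=\int\eta^2\|D^2u\| .$$

We use the classical identity

$$\int\chi\det D^2u=-\frac12\int\big(\chi_{xx}u_y^2-2\chi_{xy}u_xu_y+\chi_{yy}u_x^2\big),\qquad\chi\in C_c^\infty(B_1).$$

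For smooth $u$ it follows by integrating by parts twice, and it extends to $W^{2,2}_{\rm loc}$ by density. Take $\chi=\eta^4$. Since $\det D^2u\le0$ and $\|D^2\chi\|\le C\eta^2$, we get $\int\eta^4|\det D^2u|\le CE$. By (2.1),

$$I\le\Big(\int\eta^4|\det D^2u|\Big)^{1/2}M^{1/2}\le C(EM)^{1/2}.$$

On the other hand,

$$E=-\int\eta^2u\,\Delta u-2\int\eta u\,\nabla\eta\cdot\nabla u\le HI+CHE^{1/2}\le CH(EM)^{1/2}.$$

Hence $E\le CH^2M$ and $I\le CHM$, which is the $W^{2,1}$ estimate.

By (2.2), $\operatorname{osc}_{B_{1/2}}\partial_iu\le4I$. By the mean value theorem on a diameter, $|\partial_iu|\le H$ at some point of $B_{1/2}$. The gradient bound follows. □

*Proof of Theorem 3.3* We may assume that $u\ge0$. Let $c_0=1/(2C)$, with $C$ as in Theorem 3.1. Along a sequence $R\to\infty$ we have $\bar\mu(B_R)\le c_0\ln R$, and so $\sup_{B_{R/2}}u\le R^{1/2}u(0)$. Since $\bar\mu(B_{R/2})\le4\bar\mu(B_R)$, Theorem 3.2 gives

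$$\sup_{B_{R/4}}|\nabla u|\le C\,u(0)\,R^{-1/2}\ln R\to0$$

along this sequence. □

### 3.2 Optimality

We now show that neither (LA) nor the form of the constants can be improved. Let $\Phi\colon[1,\infty)\to[0,\infty)$ be nondecreasing. If $\liminf_{t\to\infty}\Phi(t)/t>0$, a bound on $\int_B\Phi(\mu)$ implies a bound on $\int_B\mu$, so Theorems 3.1 and 3.2 apply. Part (1) below covers every other $\Phi$.

**Theorem 3.4** (Optimality)

(1) *Let $\liminf_{t\to\infty}\Phi(t)/t=0$. Among the equations* (1.1) *with smooth coefficients and $\int_{B_1}\Phi(\mu)\le\pi\Phi(1)+1$, there are*

- *(a) equations with smooth positive solutions in $B_1$ for which $\sup_{B_{1/2}}u/u(0)$ is arbitrarily large;*
- *(b) equations with smooth solutions for which $|u|\le10$ in $B_1$ and $|\nabla u(0)|$ is arbitrarily large.*

(2) *For each $N\ge1$ there is a positive solution of an equation with $\mu\le25N$ in $B_1$ such that $\sup_{B_{1/2}}u\ge e^N\inf_{B_{1/2}}u$.*

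(3) *For each $N\ge2$ there is a solution of an equation with $\bar\mu(B_1)\le1+2N$ such that $|u|\le2$ in $B_1$ and $|\nabla u(0)|=N$.*

*Proof* In (1) and (3) we use the equation

$$u_{xx}+\mu(x)\,u_{yy}=0,\qquad\mu\ge1, \tag{3.4}$$

whose ellipticity ratio is $\mu(x)$.

(1) Let an interval and a number $K>0$ be given. For all large $t$ there is a smooth function $b$ supported in that interval, with $0\le b\le t-1$ and $\int b=K$, whose support has length at most $2K/(t-1)$. The integral of $\Phi(1+b(x))$ over $B_1\cap\{b>0\}$ is at most $4K\Phi(t)/(t-1)$. We choose $t$ so that this is at most $1/2$.

For (a), take the interval $(0,1/4)$ and $\mu=1+b$. Let $F''=\mu$, $F(0)=1$, $F'(0)=0$. Then $u=F(x)-y^2/2$ solves (3.4) and is positive in $B_1$. Moreover $u(0)=1$ and $u(1/2,0)\ge K/4$, where $K$ is arbitrary.

For (b), take the interval $(\delta,2\delta)$ with $\delta$ small, and $K=\delta^{-2}$. Put $\mu(x)=1+b(|x|)$, and define $F$ by

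$$F(0)=0,\qquad F'(x)=-x^2+2\int_{|x|}^\infty s\,b(s)\,ds .$$

Then $F''=-2x\mu$, so $u=F(x)+xy^2$ solves (3.4). The second term of $F'$ lies between $0$ and $4/\delta$, and vanishes for $|x|\ge2\delta$. Hence $|u|\le10$ in $B_1$, while $u_x(0)\ge2/\delta$.

(2) We rescale Hopf's example [10] and take $u=e^{N(x-y^2)}$. In $B_1$ we have $\det D^2u=-2N^3u^2$ and $\|D^2u\|\le7N^2u$. So $u$ solves (1.1) with $A=((D^2u)^2)^{-1/2}$. For this matrix $\mu=\|D^2u\|^2/|\det D^2u|\le25N$.

(3) Let $\delta=\pi/(2N)$. For $|x|\le\delta$ put $\mu=N^2$ and $F(x)=\sin Nx$. For $|x|>\delta$ put $\mu=1$ and $F(x)=\operatorname{sgn}(x)\cos(|x|-\delta)$. Then $u=F(x)\cosh y$ is a $C^{1,1}$ solution of (3.4) with the stated properties. □

## 4 Quasilinear Equations

In this section we study (1.2). Throughout, $g\colon[0,\infty)\to[1,\infty)$ is continuous and nondecreasing, and the following is our only assumption on the coefficients.

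**(QA)** (Growth of the ellipticity ratio) *The matrix $(a_{ij}(z,u,q))$ is Borel measurable, symmetric and positive definite, and its ellipticity ratio is at most $g(|q|)$, for all $(z,u,q)$.*

Here solutions are $C^2$ functions satisfying (1.2) at every point. Such a function also solves a linear equation (1.1), so Proposition 2.2 applies to it. In particular, at every point,

$$\|D^2u\|^2\le-g(|\nabla u|)\det D^2u . \tag{4.1}$$

The two main results of this section are the following.

**Theorem 4.1** (Interior gradient estimate) *Assume* (QA). *Let $u$ be a bounded solution of* (1.2) *in $B_r(z_0)$, and put $h=r^{-1}\operatorname{osc}_{B_r(z_0)}u$. If $|\nabla u(z_0)|>100h$, then*

$$\int_{100h}^{|\nabla u(z_0)|}\frac{s\,ds}{g(s)}\le10^4h^2 .$$

*In particular, if $\int^\infty s\,ds/g(s)=\infty$, then $|\nabla u(z_0)|$ is bounded in terms of $g$ and $h$ alone.*

**Theorem 4.2** (Optimality) *The equation*

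$$u_{xx}+g\big(|u_x|/\cosh y\big)\,u_{yy}=0 \tag{4.2}$$

*satisfies* (QA). *For every $G>0$ it has a solution in $\mathbb R^2$ with*

$$|\nabla u(0)|=G,\qquad\sup_{B_1}u^2\le5\int_0^G\frac{s\,ds}{g(s)} .$$

*In particular, if $\int^\infty s\,ds/g(s)<\infty$, then* (4.2) *admits no interior gradient estimate.*

*Remark 4.1* For $g\equiv K$, Theorem 4.1 gives $|\nabla u(z_0)|\le C\sqrt K\,h$. For $g(s)=K(1+s^2)$ it gives $|\nabla u(z_0)|\le\exp(CKh^2)$. By Theorem 4.2, neither the factor $\sqrt K$ nor the square in the exponent can be improved.

The proof of Theorem 4.1 rests on two propositions. In both, $Q=[-1,1]^2$ and $u$ is normalized as follows.

**(N)** (Normalization) *$u$ solves* (1.2) *in a neighborhood of $Q$, $|u|\le H$ on $Q$, $u(0)=0$, $D^2u(0)\ne0$, and $\nabla u(0)=(G,0)$ with $G>16H$.*

Put $w=u-Gx$. It solves the same linear equation as $u$, and in $Q$ we have

$$\{w<0\}\subset\{x>-H/G\},\qquad\{w>0\}\subset\{x<H/G\}. \tag{4.3}$$

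**Proposition 4.1** (Two crossing paths) *Assume* (QA) *and* (N). *After a reflection $y\mapsto-y$ if necessary, the rectangle $S=[-1,1]\times[\frac14,1]$ contains paths $\Gamma^-\subset\{w<0\}$ and $\Gamma^+\subset\{w>0\}$, each joining its top to its bottom, with the following properties.*

(i) *For every $(x,y)\in\Gamma^-$ with $\frac14<y<1$ there is $x'>x$ with $(x',y)\in\Gamma^+$.*

(ii) *The component $O$ of $S\setminus\Gamma^-$ containing $\Gamma^+$ lies in $\{x>-H/G\}$.*

*Proof* By (4.1), the origin is a nondegenerate saddle point of $w$. Near the origin, and apart from the origin itself, $w$ is positive along one eigendirection of $D^2w(0)$ and negative along the other. By Proposition 2.2(iv), every component of $Q\cap\{w>0\}$ or of $Q\cap\{w<0\}$ meets $\partial Q$.

We can therefore prolong short segments in the two eigendirections to polygonal paths $\gamma^+$ and $\gamma^-$ in $Q$, with endpoints on $\partial Q$, such that $\pm w>0$ on $\gamma^\pm\setminus\{0\}$. By (T2), their endpoints alternate.

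By (4.3), $\gamma^-$ has no endpoint on the left side of $Q$, and $\gamma^+$ has none on the right side. It follows that, on the top or on the bottom of $Q$, some endpoint $e^-$ of $\gamma^-$ lies to the left of some endpoint $e^+$ of $\gamma^+$. Indeed, otherwise one cut on the top and one on the bottom would separate the endpoints of $\gamma^+$ from those of $\gamma^-$.

After a reflection, $e^\pm$ lie on the top. Let $\Gamma^\pm$ be the part of $\gamma^\pm$ from $e^\pm$ to its first point with $y=1/4$.

To prove (i), follow $\Gamma^-$ from $e^-$ to $(x,y)$, and then go horizontally to $(1,y)$. By (T1) this path meets $\Gamma^+$, and it can do so only on the horizontal segment.

To prove (ii), observe that $S\cap\{x\le-H/G\}$ is connected, misses $\Gamma^-$, and contains the left side of $S$. If it met $O$, a path in $O$ would join the midpoint of that side to $e^+$. By (T1) this path would meet $\Gamma^-$, a contradiction. □

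We now define a partial Legendre transform of $u$ restricted to $\overline O$:

$$\mathcal R(p,y):=\max\{\,u(x,y)-px:(x,y)\in\overline O\,\},\qquad16H\le p\le G,\quad\tfrac14<y<1 .$$

By $\mathcal R_{pp}$ and $\mathcal R_{yy}$ we denote the lower limits, as $k\to\infty$, of the symmetric second difference quotients with step $1/k$. For a convex function of one variable, this lower limit coincides a.e. with the density of the absolutely continuous part of the second derivative.

**Proposition 4.2** (Properties of the transform) *Assume* (QA) *and* (N). *Then $\mathcal R$ is continuous, convex in each variable separately, and $|\mathcal R|\le2H$. Moreover,*

$$\int_{16H}^Gp\,\mathcal R_{pp}\,dp\le2H\quad\forall y,\qquad\int_{1/2}^{3/4}\mathcal R_{yy}\,dy\le32H\quad\forall p, \tag{4.4}$$

*and*

$$\mathcal R_{pp}\,\mathcal R_{yy}\ge\frac1{g(2p)}\qquad\text{a.e. on }(16H,G)\times(\tfrac12,\tfrac34). \tag{4.5}$$

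*Proof* Proposition 4.1(ii) gives $\mathcal R\le2H$. Since $\Gamma^+$ meets every horizontal line in $S$, (4.3) gives $\mathcal R\ge-2H$.

Fix $(p_0,y_0)$ and a maximizer $x_0$. We first show that $(x_0,y_0)$ is an interior point of $O$. We have $-H/G\le x_0\le3H/p_0$, so $|x_0|<1$. Further,

$$u-p_0x=w+(G-p_0)x .$$

By Proposition 4.1(i), the value of this function at any point of $\Gamma^-$ of height $y_0$ is exceeded at a point of $\Gamma^+$ of the same height. Thus $(x_0,y_0)\notin\Gamma^-$. Since $\overline O\setminus O\subset\Gamma^-$ and $O$ is relatively open in $S$, the assertion follows.

Consequently, $u_x=p_0$ and $\sigma:=-u_{xx}\ge0$ at $(x_0,y_0)$. Moreover,

$$\mathcal R(p,y)\ge u(x,y)-px\qquad\text{for all }p\text{ and all }(x,y)\text{ near }(x_0,y_0), \tag{4.6}$$

with equality at $(p,x,y)=(p_0,x_0,y_0)$.

*Convexity.* As a maximum of affine functions with slopes in $[-1,1]$, $\mathcal R$ is convex and 1-Lipschitz in $p$. In $y$ it is upper semicontinuous because $\overline O$ is compact, and lower semicontinuous by (4.6). So $\mathcal R$ is continuous.

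By (4.6), for every $\alpha\in\mathbb R$ the function

$$\varphi_\alpha(s)=u(x_0+\alpha s,y_0+s)-p_0(x_0+\alpha s)$$

touches $s\mapsto\mathcal R(p_0,y_0+s)$ from below at $s=0$, and

$$\varphi_\alpha''(0)=u_{yy}+2\alpha u_{xy}-\sigma\alpha^2 . \tag{4.7}$$

We can always choose $\alpha$ with $\varphi_\alpha''(0)\ge0$:

- If $\sigma>0$, the maximum of (4.7) over $\alpha$ equals $|\det D^2u|/\sigma$.
- If $\sigma=0$ and $u_{xy}\ne0$, (4.7) is unbounded above.
- If $\sigma=u_{xy}=0$, then $D^2u=0$ by (4.1).

Since $y_0$ was arbitrary, for $\varepsilon>0$ and affine $\ell$ the function $\mathcal R(p_0,y)+\varepsilon y^2-\ell(y)$ has no local maximum. Therefore $\mathcal R(p_0,\cdot)$ is convex.

*Proof of* (4.4). By convexity and the bound $|\mathcal R|\le2H$, all subgradients of $\mathcal R(p,\cdot)$ on $[\frac12,\frac34]$ have modulus at most $16H$. This gives the second inequality.

Where $\mathcal R(\cdot,y_0)$ is differentiable, (4.6) gives $\mathcal R_p=-x_0$, so that

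$$p\mathcal R_p-\mathcal R=-u(x_0,y_0)\in[-H,H].$$

The distributional derivative of $p\mathcal R_p-\mathcal R$ in $p$ is the nonnegative measure $p\,\partial_p^2\mathcal R$. This gives the first inequality.

*Proof of* (4.5). Let $(p_0,y_0)$ be a point of the indicated rectangle at which $\mathcal R_{pp}$ and $\mathcal R_{yy}$ are finite. By (4.4), almost every point is of this kind. Taking $p=p_0+s$, $x=x_0+\beta s$ and $y=y_0$ in (4.6), we get

$$\mathcal R_{pp}\ge-\sigma\beta^2-2\beta\qquad\forall\beta\in\mathbb R .$$

Hence $\sigma>0$ and $\mathcal R_{pp}\ge1/\sigma$. By (4.7), $\mathcal R_{yy}\ge|\det D^2u|/\sigma$. Since $\sigma\le\|D^2u\|$, (4.1) yields

$$\mathcal R_{pp}\mathcal R_{yy}\ge\frac{|\det D^2u|}{\sigma^2}\ge\frac1{g(|\nabla u(x_0,y_0)|)} .$$

Finally, $u_y(x_0,y_0)=\varphi_0'(0)$ is a subgradient of $\mathcal R(p_0,\cdot)$ at $y_0$. So $|\nabla u(x_0,y_0)|\le p_0+16H\le2p_0$, and (4.5) follows. □

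*Proof of Theorem 4.1* First assume (N), and put $J=\int_{16H}^Gp\,dp/g(2p)$. By (4.5),

$$\frac p{g(2p)}\le\big(p\,\mathcal R_{pp}\big)^{1/2}\Big(\frac p{g(2p)}\,\mathcal R_{yy}\Big)^{1/2}$$

almost everywhere on $(16H,G)\times(\frac12,\frac34)$. Integrating over this rectangle, and using the Cauchy–Schwarz inequality and (4.4), we obtain

$$\frac J4\le\Big(\frac H2\Big)^{1/2}(32HJ)^{1/2}.$$

Thus $J\le256H^2$, that is,

$$\int_{32H}^{2G}\frac{s\,ds}{g(s)}\le1024H^2 . \tag{4.8}$$

In the general case, replace $u$ by $z\mapsto(3/r)\,u(z_0+rz/3)$. This preserves (QA) and the values of the gradient. The new function is defined on $B_3$, has oscillation $H=3h$, and satisfies $|\nabla u(0)|>16H$. In particular, it is not affine on $B_1$.

Let $z_*\in B_1$ be a point of the closure of $\{D^2u\ne0\}$ nearest to the origin. Then $\nabla u(z_*)=\nabla u(0)$. Hence there are points $z_k\in B_1$ with $D^2u(z_k)\ne0$ and $\nabla u(z_k)\to\nabla u(0)$.

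Every square of side 2 centered at $z_k$ is compactly contained in $B_3$. After a translation, a rotation and the subtraction of a constant, (N) holds for large $k$ with $G=|\nabla u(z_k)|$. Letting $k\to\infty$ in (4.8) proves the theorem, because $32H=96h$ and $1024H^2=9216h^2$. □

*Proof of Theorem 4.2* Since $g\ge1$ is nondecreasing, (4.2) satisfies (QA). By Peano's theorem there is a local solution of

$$F''=-g(|F'|)\,F,\qquad F(0)=0,\quad F'(0)=G .$$

Differentiation shows that

$$\frac12F^2+\int_0^{|F'|}\frac{s\,ds}{g(s)}=\int_0^G\frac{s\,ds}{g(s)} .$$

So $F$ and $F'$ stay bounded, and $F$ extends to $\mathbb R$. The function $u=F(x)\cosh y$ solves (4.2), and $\nabla u(0)=(G,0)$. The bound on $u^2$ follows from the last identity, since $2\cosh^21<5$. □
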